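\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsthm,amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbf{R}}\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}\newcommand{\T}{\mathbf{T}}
\newcommand{\Ss}{\mathbf{S}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}\newcommand{\fhi}{\varphi}
\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\oU}{\overline{U}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}

\title{Existence of common fixed points for commuting diffeomorphisms\\
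close to the identity on $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider commuting diffeomorphisms of a $3$-manifold that depend smoothly on a
parameter $t$ and equal the identity at $t=0$. We prove that for small $t$ they
have a common fixed point in any region where the initial velocity of one of
them has non-zero Poincar\'e-Hopf index. In the language of foliations, this is
an index criterion for compact leaves of smooth deformations of torus
fibrations in codimension three. The $C^\infty$ case of the Bonatti-Santiago
conjecture is the special case of flows. We also show that a non-zero index
makes the compact leaves of the suspension of slowly rotating commuting flows
persist under all smooth perturbations in codimension three, and that this
fails in every higher codimension.
\end{abstract}

\section{Introduction}

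When a fibration with compact fibers is perturbed as a foliation, must some
compact leaf survive? For oriented circle bundles over a closed base of
non-zero Euler characteristic the answer is yes, by theorems of H.~Seifert and
F.~Fuller \cite{Se,Fu}. For torus fibers the question, which goes back to
H.~Rosenberg, is whether commuting diffeomorphisms close to the identity have a
common fixed point. C.~Bonatti solved it on surfaces \cite{B1,B2}. We refer to
\cite{LR,BH} for the general stability problem and to \cite{NY} for a recent
list of open questions about it.

The infinitesimal version asks for common zeros of commuting vector fields. On
surfaces this is E.~Lima's theorem \cite{Li}. In dimension $3$ one replaces the
Euler characteristic by the Poincar\'e-Hopf index $\Ind(X,U)$ of a vector field
$X$ in a relatively compact open set $U$. Whenever we write $\Ind(X,U)$, it is
understood that $X$ has no zero on $\partial U$. Bonatti and B.~Santiago
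\cite{BS} conjectured that commuting $C^1$ vector fields $X,Y$ with
$\Ind(X,U)\neq0$ have a common zero in $U$. This holds for analytic fields in
dimensions $3$ and $4$ \cite{B3} (see \cite{Hi} for more than two fields in
dimension $3$). It holds when the collinearity locus lies in a surface
\cite{BS}, and S.~Alvarez, Bonatti and Santiago proved it for $C^3$ fields that
satisfy a partial hyperbolicity condition or have an invariant transverse plane
field \cite{ABS}.

Here we return from vector fields to the question behind them.

\paragraph{Problem --} \emph{Does a non-zero index force a compact leaf for the
perturbed foliation itself, that is, a common fixed point of its holonomy?}

\medskip
A common zero of the infinitesimal holonomy gives only an approximate fixed
point. The equations are overdetermined, and the zero may be infinitely
degenerate, so even a term that is flat in the parameter could destroy it.

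\paragraph{Main results --} Objects are $C^\infty$ unless otherwise stated. A
\emph{family} on a manifold $M$ is a linear map $b\mapsto X_b$ from $\R^k$ to
vector fields. A \emph{connection} is a family $Z_b(\theta,\cdot)$ depending on
$\theta\in\T^k=\R^k/\Z^k$, and its \emph{mean} is the family
$\int Z_b\,d\theta$. The connection is \emph{flat} if the fields
$\partial_b+Z_b$ on $\T^k\times M$ commute, where $\partial_b$ differentiates
$\theta$ in the direction $b$. These fields then span a foliation $\cF_Z$. Every
$k$-dimensional foliation transverse to the manifolds $\{\theta\}\times M$ has
this form. For $Z=0$ we get the fibration by tori, and for a commuting family
$X$ we get its suspension $\cF_X$. A \emph{simple leaf} is a leaf which is the
graph of a map $\T^k\to M$.

\begin{thmA}\label{tA}
Let $U$ be a relatively compact open subset of a $3$-manifold $M$, and let
$k\geq1$.
\begin{enumerate}
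\item Let $f_1^t,\dots,f_k^t$ be commuting diffeomorphisms of $M$, depending
smoothly on $t$, with $f_i^0=\mathrm{id}$. Put
$X_b=\sum b_i\,\partial_tf_i^t|_{t=0}$. If $\Ind(X_e,U)\neq0$ for some
$e\in\R^k$, then for every small $t$ the $f_i^t$ have a common fixed point in
$U$.
\item Let $Z^t$ be flat connections, depending smoothly on $t$, with $Z^0=0$.
Let $X$ be the mean of $\partial_tZ^t|_{t=0}$. If $\Ind(X_e,U)\neq0$ for some
$e$, then for every small $t$ the foliation $\cF_{Z^t}$ has a simple leaf in
$\T^k\times U$.
\end{enumerate}
\end{thmA}

Nothing is assumed about the zeros of $X$ or about its dynamics. Taking
$Z^t=tX$ and letting $t\to0$, we obtain the smooth case of the conjecture
studied in \cite{BS,ABS}.

\begin{cor}
Commuting $C^\infty$ vector fields $X_1,\dots,X_k$ on a $3$-manifold with
$\Ind(X_1,U)\neq0$ have a common zero in $U$.
\end{cor}

One can also perturb a suspension instead of the fibration. Call a family $X$
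\emph{slow} in $U$ if, at every common zero $x\in U$, the imaginary parts of the
eigenvalues of $DX_b(x)$ have modulus at most $10^{-5}|b|$. For any $X$, the
family $tX$ is slow in $U$ when $t$ is small.

\begin{thmA}\label{tB}
Let $U$ be a relatively compact open subset of a $3$-manifold. Let $X$ be a
commuting family which is slow in $U$ and satisfies $\Ind(X_e,U)\neq0$ for some
$e$. Then every foliation of $\T^k\times U$ close enough to $\cF_X$, in the weak
$C^\infty$ topology, has a simple leaf.
\end{thmA}

The theorem of \cite{B3} on analytic vector fields still holds in dimension $4$.
For Theorem~\ref{tB}, dimension $3$ is the last one.

\begin{thmA}\label{tC}
For every $n\geq4$ there are an $n$-manifold, a relatively compact open set $U$
in it, and a commuting family $X$ with $k=2$ such that:
\begin{itemize}
\item $X$ is slow in $U$, and $\Ind(X_e,U)=2$ for some $e$;
\item on $\T^2\times U$, the foliation $\cF_X$ is a $C^\infty$ limit of
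foliations without any compact leaf.
\end{itemize}
\end{thmA}

\begin{rem}
Some bound on rotation is needed in Theorem~\ref{tB}, even for $k=1$. The field
$\dot u=2\pi iu$, $\dot z=z$ on $\C\times\R$ has index $1$. Its suspension is
conjugate to that of $z\partial_z$, whose compact leaves disappear when a small
translation in $u$ is added.
\end{rem}

\paragraph{Overview of the article --} Section~\ref{s2} reduces
Theorems~\ref{tA} and~\ref{tB} to one statement and explains the strategy.
Section~\ref{s3} finds common zeros for vector fields that commute only
approximately, and only in certain places. Section~\ref{s4} produces such fields
from a foliation. Section~\ref{s5} proves Theorem~\ref{tC}, and
Section~\ref{s6} states what is left open.

\section{Prepared connections}\label{s2}

\subsection{The setting}

\paragraph{Euclidean charts --} In Theorems~\ref{tA} and~\ref{tB} the zeros of
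$X_e$ in $U$ form a compact set. We replace $M$ by $U$, and $U$ by a relatively
compact neighbourhood of this set. Closed components of $M$ have Euler
characteristic zero, so we discard them. We then pass to the orientation cover.
This doubles the index, and simple leaves project to simple leaves. By a theorem
of Whitehead \cite{Wh}, an orientable $3$-manifold without closed components
immerses in $\R^3$. All derivatives, balls and polynomials below refer to the
local coordinates given by such an immersion.

\paragraph{Notations --} Until the end of Section~\ref{s4} we fix such $M$ and
$U$, a compact neighbourhood $V$ of $\oU$, a closed ball $\cB$ of positive
radius inside the unit ball of $\R^k$, and a family $X^\circ$ which is slow in
$M$. Norms are taken on $\T^k\times V$, and over $|b|\leq1$ for families and
connections. The constants in $O(\cdot)$ and $\lesssim$ depend only on fixed
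data.

We use the convention $[X,Y]=DY\,X-DX\,Y$. Write a connection as $Z=X+R$, where
$X$ is its mean, and put $\cL_b=\partial_b+[X_b,\cdot\,]$. Flatness reads
\begin{equation}\label{flat}
\cL_cR_b-\cL_bR_c+[X_c,X_b]+[R_c,R_b]=0 .
\end{equation}
Taking the mean gives
\begin{equation}\label{mean}
[X_c,X_b]=-\int[R_c,R_b]\,d\theta .
\end{equation}

\begin{dfn}[Prepared connections]
A flat connection $Z=X+R$, defined near $\T^k\times V$, is
\emph{$\eta$-prepared} if $|R|\leq\eta$ and if, for every $a\in\cB$, we have
$|X_a|\geq\eta^{3/2}$ on $\partial U$ and $\Ind(X_a,U)\neq0$.
\end{dfn}

\begin{thm}\label{main}
There are $r=r(k)$ and $\eta_0>0$ with the following property. If $Z$ is
$\eta$-prepared with $0<\eta\leq\eta_0$, and $\|Z-X^\circ\|_{C^r}\leq\eta_0$,
then $\cF_Z$ has a simple leaf in $\T^k\times V$.
\end{thm}

\subsection{Reduction to prepared connections}

We deduce Theorems~\ref{tA} and~\ref{tB} from Theorem~\ref{main}. Rescale $e$ so
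that $|e|<1$. Take for $\cB$ a ball around $e$ so small that no $X_a$, $a\in\cB$,
vanishes on $\partial U$.

\begin{proof}[Proof of Theorem~\ref{tB}]
Take $X^\circ=X$. For each small $\eta$, every flat connection close enough to
$X$ is $\eta$-prepared.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tA}]
For the second item take $X^\circ=0$. We have $\|Z^t\|_{C^r}=O(|t|)$, and the
mean of $Z^t$ is $tX+O(t^2)$. So for small $t\neq0$ the connection $Z^t$ is
$\eta$-prepared, with $\eta$ a constant multiple of $|t|$.

For the first item, choose a compactly supported $\vartheta\geq0$ on $\R^k$ with
$\sum_{j\in\Z^k}\vartheta(\theta-j)=1$. For $t$ small, $\theta$ near $[0,1]^k$
and $x$ near $V$, form the barycenter
\[
\Phi_\theta(x)=\sum_j\vartheta(\theta-j)\,(f_1^t)^{j_1}\cdots(f_k^t)^{j_k}(x).
\]
These maps are close to the identity. If $e_i$ is the $i$-th basis vector,
commutation gives $\Phi_{\theta+e_i}=\Phi_\theta\circ f_i^t$. Hence
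$Z^t_b=(\partial_b\Phi_\theta)\circ\Phi_\theta^{-1}$ is periodic in $\theta$. It
is a flat connection, whose leaves are locally the graphs
$\theta\mapsto\Phi_\theta(x)$, and such a leaf is simple exactly when all the
$f_i^t$ fix $x$. Finally $\partial_tZ_b^t|_{t=0}=X_{\partial_b\psi(\theta)}$,
where $\psi(\theta)=\sum_j\vartheta(\theta-j)j$. Since $\psi(\theta)-\theta$ is
periodic, the mean of this field is $X_b$. The previous case applies.
\end{proof}

\subsection{Strategy of the proof}

We would like to remove $R$ by a change of coordinates and then look for a
common zero of $X$. This cannot be done everywhere, because commuting
diffeomorphisms need not embed in flows. The first step is to see that much less
suffices: the brackets need only be small \emph{near the zeros of $X_a$, for a
set of directions $a$ of positive measure} (Proposition~\ref{zero}).

The second step removes $R$ near these zeros by a Newton scheme. The small
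divisors compare the numbers $2\pi\ip{m}{a}$, $m\in\Z^k$, with the imaginary
parts of the eigenvalues of $DX_a$. At a zero of $X_a$ which is not a common
zero, commutation gives a vector in the kernel of $DX_a$. For most $a$, Sard's
theorem puts the same vector in the image. So $0$ is a double eigenvalue, and in
dimension $3$ the whole spectrum is real (Lemma~\ref{spec}).

Moving $a$ to a generic direction is an idea taken from \cite{B3,BS,ABS}. The
quantitative form of Sard's theorem that we use follows Y.~Yomdin \cite{Yo}.
Solving the linearized equation in one direction, and recovering the others from
commutation up to a quadratic error, is J.~Moser's method \cite{Mo}.

\section{Almost commuting vector fields}\label{s3}

\subsection{A quantitative Sard lemma}

\begin{lem}\label{sard}
Let $G:V\times[-1,1]^d\to\R^l$ be $C^1$. Suppose that $\oU$ is covered by $\nu$
cubes $Q\subset V$ of side at most $1$, and that on each $Q\times[-1,1]^d$ the
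map $G$ is at $C^1$ distance at most $1$ from a polynomial map of degree at most
$d_0$. Let $L\geq2d$. Then for all $p$ outside a set of measure at most
$C(d,l,d_0)\,\nu/L$ the following holds. For every $x\in\oU$ with
$|G(x,p)|\leq9$ and every $v\in[-1,1]^d$, there is $u\in\R^3$ with
\[
|u|\leq L\qquad\text{and}\qquad|DG(x,p)(u,v)|\leq L .
\]
\end{lem}

\begin{proof}
Fix a cube $Q$ and its polynomial map $P$, and put $L'=L/2d$. Let $\Sigma$ be
the set of $(x,p)\in Q\times[-1,1]^d$ such that $|P(x,p)|\leq10$ and
\[
|u|+|DP(x,p)(u,e_1)|>L'\quad\text{for all }u .
\]
Fix $p_2,\dots,p_d$, and let $E$ be the projection of the corresponding slice of
$\Sigma$ to the $p_1$-axis. As $P,Q,L',p_2,\dots,p_d$ vary, these slices form a
single semi-algebraic family. We apply semi-algebraic choice and the
monotonicity theorem with parameters \cite[Chapters 3, 6, 7]{vdD}. They give a
section $t\mapsto x(t)$ of the slice over $E$, and a partition of $E$ into a
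uniformly bounded number of points and intervals, on each of which every
coordinate of $x(t)$ and of $P(x(t),t,p_2,\dots,p_d)$ is $C^1$ and monotone. Each
coordinate ranges in an interval of length at most $20$. Therefore
\[
L'\,\mathrm{Leb}(E)\leq\int_E\bigl(|x'|+|DP(x',e_1)|\bigr)\,dt\leq C .
\]
By Fubini's theorem the projection of $\Sigma$ to $[-1,1]^d$ has measure
$O(1/L)$.

Remove these projections, for all cubes and for all basis vectors $e_i$. For a
remaining $p$, and $x$ as in the statement, we find $u_i$ with
$|u_i|+|DP(u_i,e_i)|\leq L'$. Then $|DG(u_i,e_i)|\leq2L'$, and $u=\sum v_iu_i$
has the required properties.
\end{proof}

\subsection{Existence of a common zero}

\begin{prop}\label{zero}
Let $X$ be a family of class $C^{500}$ on $V$ with $\Ind(X_a,U)\neq0$ for all
$a\in\cB$, and let $A\subset\cB$ have positive measure. Suppose that the
following holds for arbitrarily small $\delta>0$.
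\begin{itemize}
\item[$(\ast)$] If $a\in A$, $x\in\oU$ and $|X_a(x)|\leq\delta^{1/2}$, then for
$|b|,|c|\leq1$ the derivatives of $[X_b,X_c]$ at $x$ of orders $0,\dots,3$ are
at most $\delta^6$.
\end{itemize}
Then the $X_b$ have a common zero in $U$.
\end{prop}

\begin{proof}
Suppose not. Then $\max_{|b|\leq1}|X_b|\geq\rho$ on $\oU$ for some $\rho>0$. Take
a small $\delta$ satisfying $(\ast)$ and put $L=\delta^{-1/25}$. We look for a
point that moves slowly when driven by a fast generic path in $\R^k$.

\smallskip
\emph{Step 1. A generic path.} To $p=(a_0,\dots,a_3)\in[-1,1]^{4k}$ associate
$a(s)=\sum a_ls^l/l!$. Let $\gamma$ solve
\[
\gamma'=\delta^{-1}X_{a(s)}(\gamma),\qquad\gamma(0)=x,
\]
and put $F_i(x,p)=\gamma^{(i)}(0)$ for $1\leq i\leq4$. Write
$Sp=(a_1,a_2,a_3,0)$. Moving the origin of time shows that
\begin{equation}\label{rec}
F_1=\delta^{-1}X_{a_0},\qquad F_{i+1}=DF_i\,(F_1,Sp).
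\end{equation}
So $\delta^iF_i$ is a fixed polynomial in $\delta$, $p$ and the derivatives of
$X$ of order less than $i$.

Cover $\oU$ by $O(\delta^{-3/100})$ cubes of side $\delta^{1/100}$. On each cube,
replacing $X$ by a Taylor polynomial of degree $499$ changes $F_i$ by
$O(\delta^{-4+496/100})$ in the $C^1$ norm. Hence Lemma~\ref{sard} applies to
$G_j=(L^{-i}F_i)_{i\leq j}$ for $j=1,\dots,4$, with exceptional sets of measure
$O(\delta^{1/100})$. Fix a non-exceptional $p$ with $a_0\in A$. Put $W_0=\oU$ and
\[
W_j=\{x\in\oU:\ |F_i(x,p)|\leq2L^i\text{ for }1\leq i\leq j\}.
\]
For every $x\in W_j$ and $v\in[-1,1]^{4k}$ there is $u$ with
\begin{equation}\label{lift}
|u|\leq L,\qquad|DF_i(x,p)(u,v)|\leq L^{i+1}\quad(1\leq i\leq j).
\end{equation}

\emph{Step 2. The set $W_4$ is not empty.} At each $x\in\oU$ choose $u$ as in
\eqref{lift}, for $v=Sp$ and the largest $j$ such that $x\in W_j$. The $W_j$ are
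closed and nested, and the conditions on $u$ are convex. So a partition of unity
gives a continuous vector field $w$ on $\oU$ with
\[
|w|<2L,\qquad|DF_j(w,Sp)|<2L^{j+1}\ \text{ on }W_j\quad(1\leq j\leq3).
\]
As $\delta L$ is small, $X_{a_0}-\delta w$ has non-zero index in $U$. It
therefore vanishes at some point $x$. There $F_1=w$, so $x\in W_1$. By
\eqref{rec}, $x\in W_j$ implies $x\in W_{j+1}$. Thus $x\in W_4$. Moreover
$|X_{a_0}(x)|\leq2\delta L\leq\delta^{1/2}$, so $(\ast)$ applies at $x$.

\smallskip
\emph{Step 3. Four independent vectors in $\R^3$.} Choose $|b|\leq1$ and a unit
covector $\alpha$ with $\alpha(X_b(x))\geq\rho$. Put $Y(s)=X_b(\gamma(s))$ and
$B(s)=\delta^{-1}DX_{a(s)}(\gamma(s))$, and let $T'=BT$, $T(0)=I$. We have
\[
Y'=BY+\delta^{-1}[X_{a(s)},X_b](\gamma).
\]
Since $x\in W_4$, the $i$-th derivatives of $Y$ and $\delta B$ at $0$ are
$O(L^i)$ for $i\leq4$.

For $l=0,\dots,3$ put $\pi_l(s)=s^{l+1}/(l+1)!$. Let $v_l$ be the variation of
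$p$ that adds $\pi_l'(s)b$ to $a(s)$, and let $u_l$ be given by \eqref{lift} with
$j=4$. The variation $\xi_l$ of $\gamma$ in the direction $(u_l,v_l)$ satisfies
\[
\xi_l'=B\xi_l+\delta^{-1}\pi_l'Y,\qquad\xi_l(0)=u_l,\qquad
|\xi_l^{(i)}(0)|\leq L^5\quad(1\leq i\leq4).
\]
It follows that $\xi_l=Tu_l+\delta^{-1}\pi_lY+\zeta_l$, where
\[
\zeta_l'=B\zeta_l-\delta^{-2}\pi_l\,[X_{a(s)},X_b](\gamma),\qquad\zeta_l(0)=0 .
\]
By $(\ast)$ and induction, $\zeta_l^{(i)}(0)=O(\delta^{5-i})$ for $i\leq4$.

Define a linear map $\Lambda:\R^3\to\R^4$ by
$\Lambda u=\bigl((\alpha Tu)^{(i)}(0)\bigr)_{1\leq i\leq4}$. We have shown that
\[
\Lambda(-\delta u_l)=\bigl((\pi_l\,\alpha Y)^{(i)}(0)\bigr)_{1\leq i\leq4}
+O(\delta L^5).
\]
The four main terms form a triangular matrix with entries $O(L^3)$ and diagonal
entries $\alpha(X_b(x))$. So the determinant of the four vectors
$\Lambda(-\delta u_l)$ is at least $\rho^4-O(\delta L^{14})$, which is positive
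for small $\delta$. This is impossible, since $\Lambda$ has rank at most $3$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

\subsection{Plan of the proof}

Put $N=2000$ and $q=40000$. Let $\Delta$ be the dimension of the space
$\mathcal P$ of complex polynomial vector fields on $\R^3$ of degree at most $q$.
Put
\[
\eps=\frac1{100(k+2)\Delta},\qquad r=\frac{10N}{\eps}.
\]
As $X^\circ$ is slow, compactness gives $\kappa\in(0,1)$ with the following
property. If $\|X-X^\circ\|_{C^1}\leq\kappa$, $x\in\oU$ and $|X(x)|\leq\kappa$,
then for $|b|\leq1$ the eigenvalues of $DX_b(x)$ have imaginary parts of modulus
at most $2\cdot10^{-5}$.

For a flat connection $Z=X+R$, a measurable set $A\subset\cB$ and $\delta>0$,
put
\[
K=\{x\in\oU:\ |X_a(x)|\leq\delta^4\text{ for some }a\in A\}
\]
and consider the following conditions.
\begin{enumerate}
\item[(N1)] $\|Z-X^\circ\|_{C^{500}}\leq\kappa$.
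\item[(N2)] $|\partial_\theta^\alpha\partial_x^\beta Z|
\leq\delta^{-\eps|\alpha|-|\beta|}$ for $1\leq|\alpha|+|\beta|\leq r$.
\item[(N3)] $|R(\theta,x)|\leq\delta^N$ whenever $\mathrm{dist}(x,K)<\delta$.
\end{enumerate}

\begin{prop}[Inductive step]\label{step}
Suppose that $(Z,A,\delta)$ satisfies {\rm(N1)--(N3)} and that $\delta$ is small
enough. Then there are a measurable set $A'\subset A$ and a diffeomorphism
$H(\theta,x)=(\theta,x+h(\theta,x))$, supported in $\T^k\times V$, with the
following properties. If $Z'=X'+R'$ is the pull-back of $Z$ by $H$, then
$(Z',A',\delta^{3/2})$ satisfies {\rm(N2)} and {\rm(N3)}, and
\[
\|h\|_{C^{500}}+\|Z'-Z\|_{C^{500}}\leq\delta^{1000},\qquad
|X'-X|\lesssim\delta^{2N-8},\qquad
\mathrm{Leb}(A\setminus A')\lesssim\delta^\eps .
\]
\end{prop}

We prove this in the next three subsections. No constant depends on $Z$, $A$ or
$\delta$. We use two lengths and a frequency:
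\[
s=\delta^{3/2}\ \ll\ \lambda=\delta^{5/4},\qquad\mu=\delta^{-5\eps/4}.
\]

\paragraph{Tame fields --} Fix $x_0\in\oU$ and let $B=B(x_0,10s)$. For a vector
field $F$ on $B$ put
\[
|F|_\sigma=\max_{|\beta|\leq q}\sigma^{|\beta|}|\partial^\beta F(x_0)|,\qquad
\|F\|=\max_{|\beta|\leq q}s^{|\beta|}\sup_B|\partial^\beta F| .
\]
Call $F$ \emph{tame} if its derivatives of order $q+1$ are
$O(\delta^{-10}\lambda^{-q-1})$ on $B$. In the norm $\|\cdot\|$, a tame field
differs from its Taylor polynomial of degree $q$ by
$O(\delta^{-10}(s/\lambda)^{q+1})=O(\delta^{3N})$. All norms on $\mathcal P$ are
equivalent, so for tame $F$
\begin{equation}\label{tame}
\|F\|\lesssim|F|_s+\delta^{3N},\qquad
\|F\|\lesssim\sup_{B(x_0,s)}|F|+\delta^{3N}.
\end{equation}
By (N2) each $R_b(\theta,\cdot)$ is tame. So (N3) and \eqref{mean} give, when
$x_0\in K$,
\begin{equation}\label{small}
\|R_b(\theta,\cdot)\|\lesssim\delta^N,\qquad
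\sup_B|\partial^\beta[X_c,X_b]|\lesssim\delta^{2N}s^{-1-|\beta|}
\quad(|\beta|\leq3).
\end{equation}

\subsection{The spectrum at approximate zeros}

\paragraph{Choice of $A'$ --} First remove from $A$ the vectors $a$ such that
$|\ip ma|<\mu^{-k-1}$ for some $m\in\Z^k$ with $0<|m|\leq\mu$. They have measure
$O(\mu^{-1})$.

Next apply Lemma~\ref{sard} to $G(x,a)=s^{-4}X_a(x)$, with $L=s^{-1/10}$ and
cubes of side $s^{1/50}$. By (N1), Taylor polynomials approximate $G$ within
$O(s^{-4+499/50})$ in the $C^1$ norm. Remove the exceptional set, which has
measure $O(s^{1/25})$. What remains is $A'$. Put
\[
K'=\{x\in\oU:\ |X_a(x)|\leq2s^4\text{ for some }a\in A'\}\subset K .
\]

\begin{lem}[Key lemma]\label{spec}
Let $x_0\in K'$ and $0<|m|\leq\mu$. There are $c\in\R^k$ with $|c|\leq1$ and a
real matrix $\Gamma$ such that
\[
|X_c(x_0)|\leq s^{4/3},\qquad|\Gamma-DX_c(x_0)|\lesssim s,
\]
and such that the eigenvalues $z_1,z_2,z_3$ of $\Gamma$ satisfy
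\begin{equation}\label{div}
\Bigl|2\pi i\ip mc+\sum_j\beta_jz_j-z_l\Bigr|\geq\mu^{-k-1}
\qquad(|\beta|\leq q,\ l=1,2,3).
\end{equation}
\end{lem}

\begin{proof}
\emph{Case 1. $|X_b(x_0)|\leq s^{4/3}$ for all $|b|\leq1$.} Take $c=m/|m|$ and
$\Gamma=DX_c(x_0)$. By the choice of $\kappa$, the number in \eqref{div} has
imaginary part at least $2\pi-2\cdot10^{-5}(q+1)>1$.

\emph{Case 2. For some $|b|\leq1$ the vector $Y=X_b(x_0)$ has norm
$\rho>s^{4/3}$.} Take $c\in A'$ with $|X_c(x_0)|\leq2s^4$, and put
$\Gamma_0=DX_c(x_0)$. By \eqref{small},
\[
\Gamma_0Y=\bigl(DX_b\,X_c-[X_c,X_b]\bigr)(x_0)=O(s^4).
\]
Lemma~\ref{sard} with $v=b$ gives $u$ such that $|u|\leq L$ and
$|\Gamma_0u+Y|\leq Ls^4$. The component $u'$ of $u$ orthogonal to $Y$ therefore
satisfies
\[
\Gamma_0u'+Y=O(Ls^4/\rho).
\]
We have $Ls^4/\rho^2\leq s$. So this error is much smaller than $\rho$, and
$|u'|\gtrsim\rho$. Define $\Gamma$ by $\Gamma Y=0$, $\Gamma u'=-Y$, and
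$\Gamma=\Gamma_0$ on the line orthogonal to $Y$ and $u'$. Then
$|\Gamma-\Gamma_0|\lesssim Ls^4/\rho^2\leq s$.

The real $3\times3$ matrix $\Gamma$ has $0$ as an eigenvalue of multiplicity at
least two, so all its eigenvalues are real. Now \eqref{div} follows from
$|\ip mc|\geq\mu^{-k-1}$.
\end{proof}

\subsection{Local solutions of the linearized equation}

Fix $0<|m|\leq\mu$. A hat denotes the $m$-th Fourier coefficient in $\theta$. On
such coefficients $\cL_b$ acts as $2\pi i\ip mb+[X_b,\cdot\,]$.

\begin{lem}\label{local}
For every $x_0\in K'$ there is $P_{x_0}\in\mathcal P$ such that, on
$B(x_0,10s)$,
\[
\|P_{x_0}\|\lesssim\delta^{N-1},\qquad
\|\cL_bP_{x_0}-\widehat R_b\|\lesssim\delta^{2N-3}\quad\text{for all }|b|\leq1 .
\]
If $x_0,x_1\in K'$ are at distance at most $6s$, then
$\|P_{x_0}-P_{x_1}\|\lesssim\delta^{2N-4}$.
\end{lem}

\begin{proof}
Take $c$ and $\Gamma$ from Lemma~\ref{spec}. Let
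$\mathcal M:\mathcal P\to\mathcal P$ send $P$ to the Taylor polynomial of degree
$q$ of $\cL_cP$ at $x_0$. We claim that $\mathcal M$ is invertible, with
\begin{equation}\label{inv}
|P|_\sigma\lesssim\delta^{-1/4}|\mathcal MP|_\sigma
\qquad\text{for }\sigma=s\text{ and }\sigma=\lambda .
\end{equation}

In the coordinate $(x-x_0)/\sigma$, the derivatives of $X_c$ at the origin are
$\sigma^{|\beta|-1}\partial^\beta X_c(x_0)$. They are bounded for
$1\leq|\beta|\leq5$ by (N1), and for $5\leq|\beta|\leq q+1$ by (N2). The constant
term is at most $s^{1/3}=\delta^{1/2}$. Delete the constant term of $X_c$ and
replace its linear part by $\Gamma$. This changes $\mathcal M$ by
$O(\delta^{1/2})$.

The new operator has norm $O(\mu)$ and does not decrease the order of vanishing
at $x_0$. Its eigenvalues can thus be read on homogeneous fields, and they are
the numbers in \eqref{div}. By Cramer's rule its inverse has norm
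$O(\mu^{(k+2)\Delta})=O(\delta^{-1/4})$. A perturbation of size
$O(\delta^{1/2})$ preserves this bound, which proves \eqref{inv}.

Suppose that $F$ and $\cL_cF$ are tame. Replacing $F$ by its Taylor polynomial
changes $|\cL_cF|_s$ by $O(\delta^{3N})$, because $|X_c(x_0)|\leq s$. So
\eqref{tame} and \eqref{inv} give
\begin{equation}\label{apriori}
\|F\|\lesssim\delta^{-1/4}\Bigl(\sup_{B(x_0,s)}|\cL_cF|+\delta^{3N}\Bigr).
\end{equation}

Define $P=P_{x_0}$ by requiring that $\mathcal MP$ be the Taylor polynomial of
$\widehat R_c$. By \eqref{inv} with $\sigma=\lambda$, we have
$|\partial^\beta P|\lesssim\delta^{-1/4}\lambda^{-|\beta|}$ on $B(x_0,\lambda)$.
The derivatives of $X_b$ and $\widehat R_b$ up to order $r$ are
$O(\lambda^{-|\beta|})$. Each application of some $\cL_b$ costs a factor
$O(\lambda^{-1})$ in such bounds. Hence $P_{x_0}$, $P_{x_1}$, $\widehat R_b$ and
their images under one or two operators $\cL_b$ are all tame at $x_0$.

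Put $E_b=\cL_bP-\widehat R_b$. The $q$-jet of $E_c$ at $x_0$ vanishes, so
$\|E_c\|\lesssim\delta^{3N}$. Then \eqref{small} and \eqref{apriori} give
$\|P\|\lesssim\delta^{N-1}$. By \eqref{flat} and the Jacobi identity,
\[
\cL_cE_b=\cL_bE_c+[[X_c,X_b],P]+\widehat{[R_c,R_b]} .
\]
By \eqref{small} the right side is $O(\delta^{2N-2})$ on $B$. So
\eqref{apriori} gives $\|E_b\|\lesssim\delta^{2N-3}$.

Finally $B(x_0,s)\subset B(x_1,10s)$. The bound just proved at $x_1$ holds for
every $b$, in particular for the vector $c$ chosen at $x_0$. Hence
$\cL_c(P_{x_0}-P_{x_1})=O(\delta^{2N-3})$ on $B(x_0,s)$, and \eqref{apriori}
gives the last assertion.
\end{proof}

\subsection{Glueing the local solutions}

\begin{proof}[Proof of Proposition~\ref{step}]
Take a maximal $s$-separated set $\{x_\nu\}$ in $K'$. The balls $B(x_\nu,3s)$
have bounded overlap. Choose functions $\chi_\nu$ supported in them, with
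$|\partial^\beta\chi_\nu|\lesssim s^{-|\beta|}$ and $\sum\chi_\nu=1$ on the open
$s$-neighbourhood $\Omega$ of $K'$. Let $P_{\nu,m}$ be given by
Lemma~\ref{local} at $x_\nu$, and put
\[
h(\theta,x)=\mathrm{Re}\sum_{0<|m|\leq\mu}\ \sum_\nu
\chi_\nu(x)\,P_{\nu,m}(x)\,e^{2\pi i\ip m\theta}.
\]

\emph{The linear error.} At a point of $\Omega\cap B(x_{\nu_0},3s)$ we have, for
each $m$,
\[
\cL_b\sum_\nu\chi_\nu P_{\nu,m}-\widehat R_b
=\sum_\nu\chi_\nu(\cL_bP_{\nu,m}-\widehat R_b)
+\sum_\nu(X_b\chi_\nu)(P_{\nu,m}-P_{\nu_0,m})=O(\delta^{2N-6}).
\]
There are $O(\mu^k)=O(\delta^{-1})$ values of $m$. By (N2), the modes $|m|>\mu$
of $R$ contribute $O(\mu^k(\delta^{-\eps}/\mu)^r)=O(\delta^{2N})$. Therefore
\begin{equation}\label{lin}
\cL_bh-R_b=O(\delta^{2N-7})\quad\text{on }\T^k\times\Omega .
\end{equation}

\emph{Derivatives.} The pull-back is
\[
Z'_b=(I+D_xh)^{-1}(Z_b\circ H-\partial_bh).
\]
Measure derivatives in the variables $(\mu\theta,x/s)$. Those of $h/s$, $D_xh$
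and $\partial_bh$ of orders $0,\dots,r$ are $O(\delta^{N-4})$. In particular $H$
is a diffeomorphism. By (N2), those of $Z$ of orders $1,\dots,r$ are
$O(\delta^{\eps/4})$. By the chain rule the same is true for $Z'$, so they are at
most $1$. As $\mu\leq s^{-\eps}$, this is (N2) for $Z'$ and $s$.

Writing $Z\circ H-Z=\int_0^1D_xZ(\theta,x+th)\,h\,dt$, we see in the same way
that the rescaled derivatives of $Z'-Z$ up to order $500$ are $O(\delta^{N-4})$.
Returning to $(\theta,x)$ costs at most $s^{-500}=\delta^{-750}$. This gives the
$C^{500}$ bounds.

\emph{The quadratic error.} Estimate \eqref{small} holds on the support of $h$.
So Taylor's formula gives, everywhere,
\[
Z'_b=Z_b-\cL_bh+O(\delta^{2N-8}).
\]
Since $\cL_bh$ has mean zero, $X'-X=O(\delta^{2N-8})$. Thus the set $K$ attached
to $(Z',A',s)$ lies in $K'$. By \eqref{lin}, on $\T^k\times\Omega$ we have
$R'=O(\delta^{2N-8})$, hence $|R'|\leq s^N$. This is (N3).
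\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

Put $\delta_0=\eta^{1/N}$ and $\delta_{j+1}=\delta_j^{3/2}$. If $\eta_0$ is small,
$(Z,\cB,\delta_0)$ satisfies (N1)--(N3). Apply Proposition~\ref{step}
repeatedly. Condition (N1) persists because
$\eta_0+\sum\delta_j^{1000}\leq\kappa$. We obtain connections $Z^j=X^j+R^j$,
decreasing sets $A_j$, sets $K_j$ and diffeomorphisms $H_j$. The $Z^j$ converge
in $C^{500}$ to a connection $Z^\infty$ with mean $X^\infty$, and
\[
\|X^\infty-X^j\|_{C^{500}}\lesssim\delta_j^{1000}.
\]

Let us check the hypotheses of Proposition~\ref{zero} for $X^\infty$. The set
$A=\bigcap A_j$ has positive measure, since $\sum\delta_j^\eps$ is small. We have
$|X^\infty-X|\lesssim\delta_0^{2N-8}\ll\eta^{3/2}$, so
$\Ind(X_a^\infty,U)\neq0$ for all $a\in\cB$. If $a\in A$ and
$|X_a^\infty(x)|\leq\delta_j^5$, then $x\in K_j$. By \eqref{small}, the
derivatives of $[X^\infty_b,X^\infty_c]$ at $x$ up to order $3$ are then
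$O(\delta_j^{1000})$. So $(\ast)$ holds with $\delta=\delta_j^{10}$ for large
$j$.

Hence $X^\infty$ has a common zero $x\in U$. This point lies in every $K_j$, so
$R^j(\theta,x)\to0$ by (N3). Thus $Z^\infty(\theta,x)=0$ for all $\theta$. The
norms $\|H_j-\mathrm{id}\|_{C^{500}}$ are summable, so
$H_0\circ\dots\circ H_j$ converges in $C^1$ to a map $H_\infty$ preserving
$\theta$. Its derivative sends $\partial_b+Z_b^\infty$ to $\partial_b+Z_b$.
Therefore $H_\infty(\T^k\times\{x\})$ is a simple leaf of $\cF_Z$. \qed

\section{The case of dimension four}\label{s5}

In dimension $4$ there is room for a rotating plane next to the double
eigenvalue $0$. We tune its rotation to resonate with one Fourier mode $m$, for a
whole interval of directions $a$. It suffices to prove Theorem~\ref{tC} for
$n=4$. For larger $n$, multiply by $\R^{n-4}$ and add $\ip be$ times the radial
field of this factor, both to $X_b$ and to its perturbations.

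\subsection{The commuting family}

\paragraph{The rotation --} Choose orthonormal coordinates on the parameter plane
$\R^2$ in which a unit lattice vector $m=(m_1,m_2)$ has $m_2>0$ very small. Put
$e=(0,1)$, $\ell=(\cos\fhi,\sin\fhi)$ and $\ell^\perp=(-\sin\fhi,\cos\fhi)$.

Fix $0<\kappa\ll m_2$. The set $\{|\sin\fhi|\leq\kappa\}$ consists of two arcs.
Put $c=-m_1$ on the arc around $0$ and $c=m_1$ on the arc around $\pi$. Choose
$g(\fhi)$ equal to $m_1\cos\fhi+c$ on these arcs, with $\|g\|_{C^1}=O(\kappa)$.
For $y=\varrho\,\ell(\fhi)$ put
\[
\Theta(y)=m_2y_2+\chi(\varrho)\,\varrho\,g(\fhi),\qquad
\omega=\nabla\Theta=m_2e+O(\kappa),
\]
where $\chi$ vanishes near $0$ and equals $1$ for $\varrho\geq1/2$. For
$\varrho\geq1/2$ the function $\Theta$ is homogeneous of degree one. There
$\omega$ depends only on $\fhi$, and
\begin{equation}\label{res}
\ip{\omega'}{\ell}=0,\qquad\omega=m+c\,\ell\ \text{ when }|\sin\fhi|\leq\kappa .
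\end{equation}

\paragraph{The manifold --} On $\Ss^2$ use coordinates
$(s,\fhi)\in[-2,2]\times\R/2\pi\Z$, with $y=(2-|s|)\ell$ as a chart near each
pole $s=\pm2$. Then $\omega(y)$ is smooth on $\Ss^2$. Let
$h(s)=\exp(-1/(1-s^2))$ for $|s|<1$, and $h=0$ elsewhere. Let $\lambda(s)$ be a
smooth function equal to $s$ for $|s|\leq1$ and to $0$ for $|s|\geq3/2$. On $\C$
let $E$ and $J$ be the fields $\dot u=u$ and $\dot u=iu$. On $\Ss^2\times\C$ put
\[
X_b=\ip b\ell\,(h\,\partial_s+\lambda E)+2\pi\ip b\omega J,
\]
\[
U=\bigl(\{|s|>1/2\}\cup\{|\sin\fhi|<\kappa\}\bigr)\times\{|u|<1\}.
\]
Thus $U$ lies over two polar caps joined by two thin bridges.

The fields $X_b$ commute. Since $\ip e\omega>0$, the zeros of $X_e$ are the points
with $u=0$ and either $|s|\geq1$ or $\sin\fhi=0$. They form a compact subset of
$U$. The linear homotopy from $X_e$ to $W+J$, for any field $W$ on $\Ss^2$, keeps
all zeros in $\Ss^2\times\{0\}$. So $\Ind(X_e,U)=\chi(\Ss^2)=2$. At a common zero
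the eigenvalues of $DX_b$ are $0$, $0$ and
$\ip b\ell\lambda\pm2\pi i\ip b\omega$. So $X$ is slow.

\paragraph{A change of coordinates --} The diffeomorphism
$u\mapsto e^{-2\pi i\ip m\theta}u$ of $\T^2\times U$ sends $\cF_X$ to the
suspension of
\[
\widetilde X_b=X_b-2\pi\ip bmJ .
\]
It is enough to approximate $\widetilde X$ on $U$ by commuting families whose
suspensions have no compact leaf.

\subsection{The perturbation}

\paragraph{A Riccati equation --} Work first on $\{|s|\leq3/2\}$, and put
$p(\fhi)=2\pi\ip\ell{\omega-m}$. By \eqref{res} we have
$p'=2\pi\ip{\ell^\perp}{\omega-m}$, and $p$ is constant on each bridge. We look
for families of the form
\begin{equation}\label{ansatz}
Y_b=\ip b\ell P+\ip b{\ell^\perp}Q,\qquad
P=\tilde h(s)\,\partial_s+\lambda E+pJ,\qquad Q=G\,\partial_\fhi+p'J,
\end{equation}
where $G$ is a function. For $\tilde h=h$ and $G=0$ this is $\widetilde X$. For
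the two coordinate vectors $b$ one computes
\[
[Y_{(1,0)},Y_{(0,1)}]=[P,Q]+GQ=(PG+G^2)\,\partial_\fhi .
\]
So the family commutes if $PG=-G^2$. We shall take $G>0$ near one pole and $G<0$
near the other. This requires that no orbit of $P$ run from pole to pole inside
$U$, which we arrange by a small kick on the bridges.

\paragraph{Between the caps --} For $|s|<1$ put
\[
\tau(s)=\int_0^s\frac{d\sigma}{h(\sigma)},\qquad
\Lambda(s)=\int_0^s\frac{\sigma\,d\sigma}{h(\sigma)},\qquad
v=u\,e^{-\Lambda-ip\tau}.
\]
When $\tilde h=h$ we have $P\tau=1$ and $Pv=0$. Fix $\eps>0$. As
$\Lambda\to+\infty$ when $|s|\to1$, there is $s_0\in(1/2,1)$ such that
\begin{equation}\label{thin}
|v|\leq\eps/4\quad\text{at every point of $U$ with }s_0\leq|s|<1 .
\end{equation}
Choose $s_0<s_1<s_2<1$. Let $\beta(s)$ be a fixed smooth function equal to $0$
for $s\leq-1/4$ and to $1$ for $s\geq1/4$. Let $d_0:\C\to[-1,1]$ be smooth, equal
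to $1$ on $\{|z|\leq1/4\}$ and to $-1$ on $\{|z-1|\leq1/4\}$.

On $U\cap\{|s|<s_1\}$ take $\tilde h=h$, and add to $P$ the term
$-\eps h\beta'\,\partial/\partial(\mathrm{Re}\,v)$. Then $w=v+\eps\beta(s)$ is a
first integral of $P$. For small $\delta>0$ put
\[
d=\delta\,d_0(w/\eps),\qquad G=\frac{d}{1+\tau d},
\]
so that $PG=-G^2$. The added term is supported in the bridges. There $p'=0$, and
the term commutes with $\partial_\fhi$, so the formula for the bracket remains
valid. The family therefore commutes. By \eqref{thin}, for $s_0\leq|s|<s_1$ we
have $G=1/(\tau+1/\delta)$ if $s<0$ and $G=1/(\tau-1/\delta)$ if $s>0$.

\paragraph{On the caps --} Let $\psi(s)\geq0$ be an even smooth function, equal to
$0$ for $|s|\leq s_1$ and to $1$ for $|s|\geq s_2$. For small $\alpha>0$ put
$\tilde h=h+\alpha\psi>0$. Define $\delta$ by
$1/\delta=\int_0^2ds/\tilde h$, so that $\delta\leq\alpha$. On $\{|s|>s_0\}$ use
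\eqref{ansatz} with $G=1/f$, where
\[
f(s)=\int_{-2}^s\frac{d\sigma}{\tilde h}\quad(s<0),\qquad
f(s)=-\int_s^2\frac{d\sigma}{\tilde h}\quad(s>0).
\]
As $Pf=1$, the Riccati equation holds. The two definitions agree for
$s_0<|s|<s_1$. For $|s|\geq3/2$ we continue by
\[
Y_b=\pm\alpha\ip b{\partial_y}+2\pi\ip b{\nabla\Theta-m}J,
\]
with the sign $+$ for $s<0$. This is the same formula written in the chart $y$,
because $f=\pm|y|/\alpha$ there. These fields are smooth at the poles, and they
commute because $\nabla\Theta-m$ is a gradient. We have built a commuting family
$Y$ on $U$.

\subsection{End of the proof of Theorem \ref{tC}}

\begin{lem}
The family $Y$ can be chosen arbitrarily $C^\infty$-close to $\widetilde X$.
\end{lem}

\begin{proof}
The kick is $\eps$ times a fixed smooth field. Fix $\eps$ and let $\alpha\to0$.
Then $\tilde h\to h$ in $C^\infty$. The terms containing $G$ tend to $0$ in
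$C^\infty$ for $|s|\leq s_2$ and for $|s|\geq1$, by the explicit formulas.

For $s_2\leq|s|\leq1$ we have $|\alpha f|\geq1$ and
$(\alpha f)'=\alpha/(h+\alpha)$. For every $\gamma>0$, each derivative of $h$ is
$O(h^{1-\gamma})$. So the $j$-th derivative of $\alpha/(h+\alpha)$ is
$O(\alpha^{-j\gamma})$. It follows that $G=\alpha/(\alpha f)$ is
$O(\alpha^{1/2})$ in every $C^j$ norm.
\end{proof}

\begin{lem}
The foliation $\cF_Y$ of $\T^2\times U$ has no compact leaf.
\end{lem}

\begin{proof}
Away from the poles $Ps=\tilde h>0$, and near the poles the leaves project onto
open subsets of $\Ss^2$. So on a compact leaf the minimum of $s$ is $-2$, and the
leaf contains a point with $\fhi=0$ and $s<-s_0$.

Follow from this point the field $\partial_b+Y_b$ with $b=(1,0)$. It is complete
on the leaf. Along this orbit $\fhi=0$ and $Y_b=P$, so the orbit passes through
$s=-s_0$ and then through $s=s_0$. In between $w$ is constant, so $v$ changes by
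$-\eps$. This contradicts \eqref{thin}.
\end{proof}

The two lemmas prove Theorem~\ref{tC}. \qed

\section{Conclusion}\label{s6}

\paragraph{Higher codimension --} We have not proved or disproved
Theorem~\ref{tA} in dimension $4$ or more. Nor have we decided whether commuting
diffeomorphisms $C^\infty$-close to the identity on a closed manifold of such
dimension, with non-zero Euler characteristic, have a common fixed point. The
essential use of the dimension is in Lemma~\ref{spec}, and Theorem~\ref{tC} shows
that the resonances excluded there can really destroy compact leaves. That example
is semi-local: the resonant orbits leave $U$. On a closed manifold one would have
to follow them.

\paragraph{Regularity --} Theorem~\ref{main} needs closeness in $C^r$ for a finite
but very large $r$, which we did not try to reduce. On surfaces $C^1$ closeness
suffices \cite{B1,B2}. Our method says nothing in that topology.

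\end{document}
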